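# Counting and sampling hypergraph independent sets and colourings up to the hardness thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordewich, Dyer and Karpinski sampled independent sets of hypergraphs with edge size $k$ and degree $\Delta\le k-2$, and colourings of 3-uniform hypergraphs with $q\ge\frac32\Delta+1$ colours. We improve these ranges, and the best later ones, to within constant factors of NP-hardness. For 3-uniform hypergraphs, $q\ge7\sqrt\Delta$ colours suffice. We count deterministically, and sample, $q$-colourings for $\Delta\le q^{k/2}/8$, and independent sets and $k$-SAT solutions for $\Delta\le2^{k/2}/8$. On linear hypergraphs, the Glauber dynamics for independent sets mixes rapidly up to $\Delta=(1-o(1))2^{k-1}$, beyond the tree uniqueness threshold.

## 1. Previous and new results

A set of vertices is *independent* if it contains no edge. A colouring is *proper* if no edge is monochromatic. A hypergraph is *linear* if any two edges share at most one vertex.

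### Previous results

Consider $k$-uniform hypergraphs of maximum degree $\Delta$. Bordewich, Dyer and Karpinski [1, Theorems 3.1, 4.1 and 5.1] proved rapid mixing of the Glauber dynamics for independent sets (equivalently, monotone SAT) when $\Delta\le k-2$. They did the same for 3-uniform colourings when $q\ge\lceil\frac32\Delta+1\rceil$. The best later results that I know are as follows, where $c$ denotes an absolute constant.

* **Independent sets.** Hermon, Sly and Zhang [2] proved $O(n\log n)$ mixing for $\Delta\le c2^{k/2}$, and for $\Delta\le c2^k/k^2$ on linear hypergraphs. Approximate counting is NP-hard for $\Delta\ge5\cdot2^{k/2}$ [3], and for $\Delta\ge5\cdot2^{k-1}+1$ on linear hypergraphs [4]. Qiu and Wang [4] ask whether the linear threshold has order $2^k/k^2$, $2^k/k$ (tree uniqueness) or $2^k$.
* **General constraints.** Following a long line of work, including [5], Liu, Wang, Yin, Zhang and Zhou [6] count and sample when $4ep(D+1)^2\le1$. Here $p$ is the violation probability and $D$ the dependency degree; see also [7, 8]. This gives $\Delta\le c2^{k/2}/k$ for $k$-SAT and for deterministic counting of independent sets. It gives $\Delta\le cq^{(k-1)/2}/k$ for colourings.
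* **Colourings.** For $k=3$, the condition of [6] is more restrictive than that of [1]. Approximate counting is NP-hard for even $q,k\ge4$ and $\Delta\ge5q^{k/2}$ [9].

### New results

Let $V$ be a set of $n$ variables with values in $[q]$. A *literal* is a pair $(v,c)\in V\times[q]$, and a *pattern* is a set of literals on distinct variables. A *$(q,k,\Delta)$-system* is a list of patterns, each of size at least $k$, such that every literal lies in at most $\Delta$ of them. A *solution* is an assignment containing none of the patterns.

Independent sets and CNF formulas give systems with $q=2$. Proper colourings give systems with $q$ patterns per edge. For both hypergraph problems, $\Delta$ is the maximum degree.

**Theorem 1.** *Fix integers $q,\Delta\ge2$ and $k\ge3$ satisfying (A) or (B):*

* **(A)** *$k\ge4$ and $\Delta\le q^{k/2}/8$, or $k\ge12$ and $\Delta\le q^{k/2}/4$;*
* **(B)** *$\Delta\le(q/7)^{\lceil k/2\rceil}$.*

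*Then every $(q,k,\Delta)$-system has a solution. In time polynomial in $n$ and $1/\varepsilon$, one can deterministically approximate the number of solutions within a factor $1\pm\varepsilon$. In such time one can also sample from the uniform distribution on solutions within total variation distance $\varepsilon$.*

The second theorem concerns the Markov chain of [1] itself. For $k\ge2$ put
$$\Delta_k=2^{k-1}-\sum_{i=1}^{k-2}\frac1i\binom{k-2}{i}.$$
Then $2^{k-2}<\Delta_k\le2^{k-1}$, so $\Delta_k$ increases with $k$. Using $1/i\le2/(i+1)$ gives $\Delta_k\ge(1-\frac2{k-1})2^{k-1}$.

**Theorem 2.** *Consider a linear hypergraph with $n$ vertices, edges of size at least $k$, and maximum degree $\Delta<\Delta_k$. The Glauber dynamics on its independent sets has spectral gap at least $(1-\Delta/\Delta_k)/n$, and mixing time*
$$O\!\left(\frac{n(n+\log(1/\varepsilon))}{1-\Delta/\Delta_k}\right).$$
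*For fixed $k$ and $\Delta<\Delta_k$, this gives an FPRAS for the number of independent sets.*

The table compares the bounds on $\Delta$.

| Problem | Best previous | This paper | NP-hard from |
|---|---|---|---|
| Independent sets, linear hypergraphs | $c2^k/k^2$ [2] | $(1-o(1))2^{k-1}$ | $5\cdot2^{k-1}+1$ [4] |
| Independent sets, deterministic counting | $c2^{k/2}/k$ [6] | $2^{k/2}/8$ | $5\cdot2^{k/2}$ [3] |
| $k$-SAT | $c2^{k/2}/k$ [6] | $2^{k/2}/8$ | $5\cdot2^{k/2}$ [3] |
| Colourings, 3-uniform | $2(q-1)/3$ [1] | $q^2/49$ | $4q^2$ (Section 6) |
| Colourings, even $k\ge4$ | $cq^{(k-1)/2}/k$ [6] | $q^{k/2}/8$ | $5q^{k/2}$ [9] |
| Colourings, odd $k\ge5$ | $cq^{(k-1)/2}/k$ [6] | $\max\{q^{k/2}/8,\ (q/7)^{(k+1)/2}\}$ | $5q^{(k+1)/2}$ [9] |

The last two hardness entries require even $q\ge4$. The last one is for edges of size *at least* $k$, since it uses $(k+1)$-uniform instances. In that row the remaining gap is a constant factor in $q$. In every other row it is a constant factor in $\Delta$. In particular, the answer to the question of Qiu and Wang is $\Theta(2^k)$.

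The improvements concern the range of parameters rather than the running time. The exponent in Theorem 1 depends on $q,k,\Delta$, and the randomised algorithms of [2, 6] are faster where they apply. For randomised counting of independent sets in unrestricted hypergraphs, [2] already has the optimal order. There Theorem 1 adds determinism and an explicit constant.

Theorem 1 does not use the Glauber dynamics, which can be reducible in this range (Section 6).

### Method

We prove Theorem 1 by a linear recursion in the spirit of the Kirkwood–Salsburg equations [10]. Large constraints are removed by inclusion–exclusion, which also underlies [6]. Small constraints are too likely to be violated for this to converge, so we *decouple* them from the rest of the system one variable at a time. The recursion contracts in a potential that weights a constraint by its remaining size, as does the metric of [1].

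Theorem 2 uses Knabe's device of squaring the generator [11], which is closely related to the Bochner method of [12].

## 2. Three rewriting rules

Fix a $(q,k,\Delta)$-system $\Psi$, and order its variables and patterns. Let $\mathbb E$ be the uniform average over $[q]^V$ and $\mathbb E_u$ the average over the variable $u$. Write $\|F\|=\mathbb E|F|$, and write $F\equiv G$ if $\mathbb EF=\mathbb EG$.

Let $[C]$ be the indicator that the pattern $C$ occurs. Two patterns are *compatible* if they agree on their common variables. We identify a list $\Phi$ of patterns with the function $\prod_{C\in\Phi}(1-[C])$. Unions of lists keep multiplicities. Put $Z=\mathbb E\Psi$, so that there are $q^nZ$ solutions.

**States.** For $W\subseteq V$, let $\Psi_W$ consist of the patterns of $\Psi$ with no variable in $W$. A *state* is a pair $s=(W,\Phi)$, where $\Phi$ is obtained by choosing some patterns of $\Psi\setminus\Psi_W$ and replacing each by a sub-pattern with no variable in $W$. Put
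$$F_s=\Phi\cdot\Psi_W .$$
There are finitely many states. In each state, every literal lies in at most $\Delta$ patterns of $\Phi\cup\Psi_W$.

A state is *dead* if $\Phi$ contains the empty pattern, in which case $F_s=0$. Otherwise it is *live*. The *terminal* state is $(\emptyset,\emptyset)$, whose function is $\Psi$.

**Pinning.** Let $P$ be a pattern with no variable in $W$, and let $W'=W\cup\operatorname{var}(P)$. Define the state $s|P=(W',\Phi')$ by
$$\Phi'=\{C\setminus P:\ C\in\Phi\cup(\Psi_W\setminus\Psi_{W'}),\ C\text{ compatible with }P\}.$$
The function $F_{s|P}$ does not depend on the variables of $P$, and
$$[P]F_s=[P]F_{s|P}\equiv q^{-|P|}F_{s|P}.\tag{1}$$

**Splitting at a variable $u$.** If a pattern $C$ involves $u$, let $C_u$ be its value at $u$, and let $C^-$ be $C$ without that literal. For a list $\Lambda$, define:

* $\Lambda^*$, the patterns of $\Lambda$ not involving $u$;
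* $\Lambda^c=\Lambda^*\cup\{C^-:C\in\Lambda,\ C_u=c\}$, the result of substituting $u=c$;
* $\Lambda_{<C}=\{D^-:D\in\Lambda\text{ precedes }C,\ D_u=C_u\}$.

Classifying by the first pattern that occurs gives
$$\Lambda^*-\Lambda^c=\sum_{C\in\Lambda:\ C_u=c}[C^-]\,\Lambda_{<C}\,\Lambda^*.\tag{2}$$

Section 3 classifies patterns as *long* or *short* by their size. Exactly one of the following rules applies to each live nonterminal state $s=(W,\Phi)$.

**Restore ($\Phi$ is empty).** Let $u$ be the first variable of $W$, and let $\Lambda=\Psi_{W-u}$, so that $\Lambda^*=\Psi_W$. Averaging (2) over $c$ gives
$$F_s=\mathbb E_u\Lambda+\frac1q\sum_B[B^-]\,\Lambda_{<B}\,\Psi_W,$$
where $B$ ranges over the patterns of $\Lambda$ involving $u$. By (1),
$$F_s\equiv F_{(W-u,\emptyset)}+\sum_Bq^{-|B|}F_{(W,\Lambda_{<B})|B^-}.\tag{R}$$

**Expand ($\Phi$ has a long pattern).** Let $C$ be the first long pattern and let $t=(W,\Phi-C)$. Then $F_s=F_t-[C]F_t$, so
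$$F_s\equiv F_t-q^{-|C|}F_{t|C}.\tag{E}$$

**Decouple ($\Phi$ is nonempty and all its patterns are short).** Let $u$ be the first variable occurring in $\Phi$, and let $\Lambda=\Psi_W$. Put $\kappa(c,c')=q^{-1}\mathbf 1_{c=c'}-q^{-2}$. The rows and columns of $\kappa$ sum to zero, so
$$\mathbb E_u(\Phi\Lambda)-(\mathbb E_u\Phi)(\mathbb E_u\Lambda)=\sum_{c,c'}\kappa(c,c')(\Phi^*-\Phi^c)(\Lambda^*-\Lambda^{c'}).$$
Apply (2) to both factors, and then apply (1). We get
$$F_s\equiv\frac1q\sum_cF_{(W,\Phi^c)}+\sum_{C,B}\kappa(C_u,B_u)\,q^{-|P|}F_{s(C,B)}.\tag{D}$$
Here $C\in\Phi$ and $B\in\Lambda$ both involve $u$, the patterns $C^-$ and $B^-$ are compatible, and
$$P=C^-\cup B^-,\qquad s(C,B)=(W+u,\ \Phi^*\cup\Phi_{<C}\cup\Lambda_{<B})\,|\,P .$$
For each $C$ we have
$$\sum_B|\kappa(C_u,B_u)|\le\frac{2\Delta}q\Big(1-\frac1q\Big).\tag{3}$$

After dropping dead states, each rule has the form $F_s\equiv\sum_jw_jF_{s_j}$, with at most $q+q^2\Delta^2$ terms.

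## 3. The rules contract

**Lemma 3.** *Under (A) or (B), one can define "long" so that the following holds. There are constants $\delta\in(0,1)$ and $a\in(1,2]$, depending only on $q,k,\Delta$, and a positive function $\Gamma$ on live states with $\Gamma(W,\emptyset)=a^{|W|}$, such that*
$$\sum_j|w_j|\,\Gamma(s_j)\le(1-\delta)\Gamma(s)\tag{4}$$
*for every live nonterminal state $s$.*

Call the left side of (4), divided by $\Gamma(s)$, the *ratio* of the rule. Our formulas for $\Gamma$ are nonnegative on dead states, so dead terms may be included in upper bounds.

In both cases we choose constants $1<a<b<q$ and a weight function $x\ge0$, and put
$$\rho=b/q,\qquad U(W,\Phi)=a^{|W|}\exp\sum_{C\in\Phi}x(|C|).$$
The choices will satisfy
$$U(s|P)\le b^{|P|}U(s),\qquad a\exp\sum_{D\in\Lambda_{<B}}x(|D|)\le b,\tag{5}$$
where $\Lambda_{<B}$ is as in (R) or (D). Such a list has at most $\Delta$ patterns, each of size at least $k-1$.

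There are at most $q\Delta$ patterns $B$ in (R). So (5) bounds the ratio of (R), measured with $U$, by
$$(1+q\Delta\rho^k)/a.\tag{6}$$

### 3.1 Proof under (A)

Let $\gamma=1/4$ if $k\ge12$ and $\gamma=1/8$ otherwise, so that $\Delta\le\gamma q^{k/2}$. Put $\theta=kq^{1-k/2}$, which is decreasing in $q$ and in $k\ge4$.

If $k\ge12$, then $\theta\le3/8$. Otherwise $q^{k/2}\ge8\Delta\ge16$. This forces $k\ge8$ when $q=2$ and $k\ge6$ when $q=3$, while $k\ge4$ always. Hence $\theta\le1$. In both cases,
$$\theta\le1,\qquad 4\gamma\theta\le\ln4-4\gamma.\tag{7}$$

Call a pattern long if its size exceeds $k/2$. Set
$$y=\frac{2\gamma}\Delta,\qquad b=4^{1/k},\qquad a=be^{-2\Delta y/k}=e^{(\ln4-4\gamma)/k},$$
$$x(j)=\begin{cases}y,& j\le k/2,\\ 2y(k-j)/k,& k/2\le j\le k-1,\\ 2y/k,& j\ge k-1,\end{cases}$$
and take $\Gamma=U$.

**Proof of (5).** Suppose that pinning removes $i\ge1$ literals from a pattern. If the pattern was in $\Phi$, its weight rises by at most $2yi/k$. If it was in $\Psi_W$, it enters with size at least $k-i$, and hence with weight at most $2yi/k$. At most $\Delta|P|$ literals are removed in total. So $U$ grows by a factor at most $(ae^{2\Delta y/k})^{|P|}=b^{|P|}$. The second inequality holds because each pattern of $\Lambda_{<B}$ has weight $2y/k$.

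**Restore.** By (7),
$$q\Delta\rho^k=4\Delta q^{1-k}\le4\gamma\theta/k\le\ln a.$$
So (6) is at most $(1+\ln a)/a<1$.

**Expand.** We have
$$\rho^{k/2}=2q^{-k/2}\le y,\qquad \rho^{k-1}\le y\cdot\frac2b\,q^{1-k/2}\le\frac{2y}k .$$
Since $j\mapsto\rho^j$ is convex and decreasing, $\rho^j\le x(j)$ for all $j\ge k/2$. With $j=|C|$, the ratio of (E) is therefore at most
$$e^{-x(j)}(1+\rho^j)\le e^{-x(j)}(1+x(j))\le e^{-2y/k}(1+2y/k)<1.$$

**Decouple.** Every short pattern has weight $y$. Let $d_c$ be the number of patterns of $\Phi$ containing $(u,c)$. Put $d=\sum_cd_c\ge1$ and $\Gamma^*=e^{-dy}\Gamma(s)$. The first sum in (D) contributes $\Gamma^*q^{-1}\sum_ce^{d_cy}$.

If $\Phi_{<C}$ has $i$ patterns, then (5) and $|P|\ge k-1$ give
$$q^{-|P|}\Gamma(s(C,B))\le\Gamma^*e^{iy}\,b\rho^{k-1}.$$
Also $2\Delta\rho^k\le2\Delta y^2\le y$. By (3), the second sum in (D) contributes at most
$$\Gamma^*\Big(1-\frac1q\Big)y\sum_c\sum_{i=0}^{d_c-1}e^{iy}.$$

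Put $\beta=\frac1q+(1-\frac1q)\frac y{e^y-1}<1$. The total contribution is at most
$$\Gamma^*\Big(1+\beta\sum_c(e^{d_cy}-1)\Big)\le\Gamma^*\big(1+\beta(e^{dy}-1)\big).$$
So the ratio is at most $\beta+(1-\beta)e^{-y}<1$. This proves Lemma 3 under (A). ∎

### 3.2 Proof under (B)

Here the potential also records the probability that the short patterns are avoided.

Let $h=\lceil k/2\rceil\ge2$, and call a pattern long if its size is at least $h$. Set
$$y=\frac1{7\Delta},\qquad b=\frac54,\qquad a=be^{-1/7}>1.08,\qquad x(j)=\frac yh\min(j,h).$$
Condition (B) gives $2\rho<1$ and $\Delta(2\rho)^h\le(5/14)^h$. Since $k-1\ge h\ge2$, it follows that
$$(2\rho)^h\le y,\qquad q\Delta\rho^k\le\frac54\Big(\frac5{28}\Big)^2<0.04,\qquad \Delta(2b)^{h-1}(2\rho)^h\le\frac25\Big(\frac{25}{28}\Big)^h<\frac12.\tag{8}$$

Pinning $P$ does not raise the weight of any old pattern. It brings in at most $\Delta|P|$ new patterns, and every pattern has weight at most $y$. Since $ae^{\Delta y}=b$, both inequalities in (5) hold.

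Let $\omega$ be a random partial assignment. Independently, each variable is *blank* with probability $1/2$, and takes each value with probability $1/(2q)$. A pattern occurs in $\omega$ if all its literals do. Define
$$M(\Phi)=\Pr(\text{no short pattern of }\Phi\text{ occurs in }\omega),\qquad\Gamma(W,\Phi)=U(W,\Phi)\,M(\Phi).$$
We also write $M(s)$ for $M(\Phi)$. The all-blank outcome shows that $\Gamma>0$ on live states.

Short patterns with no variable in $P$ survive the pinning of $P$. The other short patterns cannot occur when all variables of $P$ are blank. Hence
$$M(s|P)\le2^{|P|}M(s).\tag{9}$$

**Restore.** Here $M(s)=1$, and $M\le1$ everywhere. By (6) and (8), the ratio is at most $1.04/1.08$.

**Expand.** Deleting a long pattern leaves $M$ unchanged. By (5), (8) and (9), the ratio is at most
$$e^{-y}(1+(2\rho)^h)\le e^{-y}(1+y)<1.$$

**Decouple.** For $C\in\Phi$ involving $u$, let
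$$m_C=\Pr(C^-\text{ occurs in }\omega\text{, and no pattern of }\Phi^*\cup\Phi_{<C}\text{ does}).$$
Identity (2) also holds on partial assignments. Therefore
$$\frac1q\sum_cM(\Phi^c)=M(\Phi^*)-\frac1q\sum_Cm_C,\qquad M(\Phi)=M(\Phi^*)-\frac1{2q}\sum_Cm_C.\tag{10}$$
The difference between these two quantities will pay for the second sum in (D).

Put $U'=e^{-y/h}U(s)$. Substituting for $u$ shortens or deletes a short pattern, so $U(W,\Phi^c)\le U'$. The pattern $C$ is deleted in forming $s(C,B)$, so (5) gives
$$U(s(C,B))\le b^{|P|+1}U'.$$

Write $P$ as a disjoint union $C^-\cup Q$. Then
$$|C^-|\le h-2,\qquad |Q|\ge(k-1)-(h-2)\ge h.$$
Consider three events:

1. $C^-$ occurs in $\omega$;
2. all variables of $Q$ are blank;
3. no short pattern in the list of $s(C,B)$ occurs.

They depend on disjoint sets of variables, so they are independent. Together they imply the event defining $m_C$. To see this, suppose that events 1 and 2 hold and that some $D\in\Phi^*\cup\Phi_{<C}$ occurs. Then $D$ agrees with $C^-$ and avoids the variables of $Q$, so it is compatible with $P$. Thus $D\setminus P$ is a short pattern of $s(C,B)$ that occurs, and event 3 fails.

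It follows that $M(s(C,B))\le(2q)^{|C^-|}2^{|Q|}m_C$. Hence
$$q^{-|P|}\Gamma(s(C,B))\le U'\,b\,(2b)^{|C^-|}(2\rho)^{|Q|}m_C\le U'\,b\,(2b)^{h-2}(2\rho)^hm_C .$$
By (3) and (8), the second sum in (D) contributes at most $\frac{U'}{2q}\sum_Cm_C$. By (10), the total contribution is at most
$$U'\Big(M(\Phi^*)-\frac1q\sum_Cm_C+\frac1{2q}\sum_Cm_C\Big)=U'M(\Phi)=e^{-y/h}\Gamma(s).$$
This proves Lemma 3 under (B). ∎

## 4. Proof of Theorem 1

### Existence

Consider the maximum of $\mathbb EF_s/\Gamma(s)$ over live states. It is positive because $F_{(V,\emptyset)}=1$. By (4), it cannot be attained at a nonterminal state. So it equals $Z$, and
$$Z>0,\qquad\|F_s\|\le Z\,\Gamma(s)\quad\text{for every live }s.\tag{11}$$

### Counting

Let $0<\varepsilon<1$ and $\eta=\varepsilon/(10n)$. Fix a variable $v$ and put $f=\Psi_{\{v\}}$, the function of the state $(\{v\},\emptyset)$.

Starting from this state, perform $T$ rounds, each rewriting every nonterminal term. By (4), after $t$ rounds the nonterminal terms $wF_s$ satisfy
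$$\sum|w|\,\Gamma(s)\le2(1-\delta)^t.\tag{12}$$
Take $T=\lceil\delta^{-1}\ln(2/\eta)\rceil$. Each rule has boundedly many terms, so the computation takes polynomial time in exact rational arithmetic. By (11) and (12), it gives
$$f\equiv r\Psi+R,\qquad\|R\|\le\eta Z,\tag{13}$$
where $r$ is the total coefficient of the terminal state and $R$ is the sum of the other terms. Since $\mathbb Ef\ge Z$, the number $r$ approximates $\mathbb Ef/Z$ within a factor $1\pm\eta$. In particular $r>0$.

Let $V=\{v_1,\dots,v_n\}$, and let $\Psi^{(i)}$ consist of the patterns whose variables all lie in $\{v_1,\dots,v_i\}$. Each $\Psi^{(i)}$ is a $(q,k,\Delta)$-system on $V$. Applying (13) to it with $v=v_i$ approximates $\mathbb E\Psi^{(i-1)}/\mathbb E\Psi^{(i)}$. The product of these $n$ ratios is $1/Z$. This gives $q^nZ$ within a factor $1\pm\varepsilon$.

### Sampling

As in [6], we insert constraints gradually while maintaining a sample. We turn (13) into a flow on assignments, and follow the flow from a solution of $f$ to a solution of $\Psi$.

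**A pointwise form of (13).** Write $\partial_uG=G-\mathbb E_uG$. The derivation of each rule shows that
$$H=F_s-\sum_jw_jq^{|P_j|}[P_j]F_{s_j}\qquad\text{satisfies}\qquad\mathbb E_uH=0 .$$
Here $P_j$ is the pattern pinned in term $j$, possibly empty, and $u$ is the variable used by the rule. For (E), $H=0$ and any $u$ will do. Thus $H=\partial_uH$, and $\|H\|\le2Z\Gamma(s)$ by (4) and (11).

Let $P_j$ have variables $u_1,\dots,u_\ell$, and put $A_j=q^{\ell}[P_j]F_{s_j}$. Telescoping gives
$$A_j-F_{s_j}=\sum_{i=1}^{\ell}\partial_{u_i}\big(\mathbb E_{u_1}\cdots\mathbb E_{u_{i-1}}A_j\big).$$
Each function in brackets has norm $\|F_{s_j}\|$. It is also explicit, because each averaging just removes one literal of $P_j$ and one factor $q$.

So the two sides of a rule differ by a sum of terms $\partial_uG$, in which the functions $G$ have total norm at most $(n+2)Z\Gamma(s)$. Summing over the whole expansion and using (12) gives
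$$f=r\Psi+R+\sum_{u\in V}\partial_uG_u,\qquad\sum_u\|G_u\|\le KZ,\qquad K=\frac{2(n+2)}\delta.\tag{14}$$
The functions $R$ and $G_u$ can be evaluated at any assignment in polynomial time.

**The walk.** Let $R^+$ and $R^-$ be the positive and negative parts of $R$. For assignments $\sigma,\tau$ differing exactly at $u$, put
$$J(\sigma,\tau)=q^{-1}\max\{G_u(\sigma)-G_u(\tau),0\}.$$
Put $J=0$ on all other pairs, and let $\nu=f+R^-$. The identity in (14) says that
$$m(\sigma):=r\Psi(\sigma)+R^+(\sigma)+\sum_\tau J(\sigma,\tau)=\nu(\sigma)+\sum_\tau J(\tau,\sigma).\tag{15}$$
At an assignment $\sigma$ with $m(\sigma)>0$, the walk does one of three things:

* it outputs $\sigma$, with probability $r\Psi(\sigma)/m(\sigma)$;
* it fails, with probability $R^+(\sigma)/m(\sigma)$;
* it moves to $\tau$, with probability $N(\sigma,\tau)=J(\sigma,\tau)/m(\sigma)$.

If $m(\sigma)=0$, put $N(\sigma,\cdot)=0$. A walk started in the support of $\nu$ never visits such a $\sigma$.

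First start the walk from the unnormalised measure $\nu$. By (15), $m=\nu+mN$, so the occupation measure $\sum_{t\ge0}\nu N^t$ is at most $m$. Hence the walk stops almost surely. Its output measure is at most $r\Psi$, and its failure measure is at most $R^+$. Both bounds are equalities, because $\mathbb E\nu=\mathbb E(r\Psi+R^+)$.

Now normalise $\nu$, and use $\mathbb E\nu\ge Z$. Conditional on success, the output is exactly uniform on the solutions of $\Psi$. The failure probability is at most $\eta$. The expected number of steps is at most
$$\frac{\mathbb Em}{\mathbb E\nu}\le1+\frac{\sum_u\|G_u\|}{Z}\le1+K.$$

Finally make three changes, each costing at most $\eta$ in total variation:

1. Start from a uniform solution of $f$ instead of from $\nu$. The cost is at most $\|R^-\|/\mathbb E\nu$.
2. Declare failure after $\lceil(1+K)/\eta\rceil$ steps.
3. Implement the random choices with polynomially many fair bits.

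The resulting polynomial-time procedure turns a uniform solution of $f$ into a uniform solution of $\Psi$, with error at most $4\eta$. Start from a uniform assignment, and apply the procedure to $\Psi^{(1)},\dots,\Psi^{(n)}$ in turn. The total error is at most $4n\eta\le\varepsilon$. ∎

## 5. Proof of Theorem 2

Let $\mu$ be the uniform distribution on independent sets. Let $E_v$ be conditional expectation under $\mu$ given the states of all vertices other than $v$. Then $\Pi_v=I-E_v$ is an orthogonal projection on $L^2(\mu)$. Put $L=\sum_v\Pi_v$.

The Glauber dynamics of [1] picks a uniform vertex and flips it with probability $1/2$, provided that the result is independent. Its transition operator is $I-L/n=\frac1n\sum_vE_v$, which is positive semidefinite.

**Lemma 4.** *For the hypergraph consisting of one edge on $m\ge2$ vertices, every nonzero eigenvalue of $L$ is at least $1-1/\Delta_m$.*

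*Proof.* The state space is $\Omega=\{0,1\}^m\setminus\{\mathbf 1\}$. Let $f$ have mean zero on $\Omega$. Extend it to the cube by letting $f(\mathbf 1)$ be the average of $f$ over the $m$ neighbours of $\mathbf 1$. Write
$$f(z)=\sum_S\hat f(S)\prod_{i\in S}(2z_i-1),\qquad g_i=\sum_{S\ni i}\hat f(S),\qquad G=\sum_ig_i^2 .$$
The difference between $f(\mathbf 1)$ and the value at its $i$th neighbour is $2g_i$. Hence $\sum_ig_i=0$.

The sum $\sum_\Omega f\cdot Lf$ is half the sum of the squared differences of $f$ across the cube edges inside $\Omega$. Subtracting the $m$ missing edges from the full cube gives
$$2^{-m}\sum_\Omega f\cdot Lf=\sum_S|S|\hat f(S)^2-2^{1-m}G.\tag{16}$$

Put $g(S)=\sum_{i\in S}g_i$, so that $G=\sum_S\hat f(S)g(S)$. Since $\sum_ig_i=0$,
$$\sum_{|S|=j}g(S)^2=\left(\binom{m-1}{j-1}-\binom{m-2}{j-2}\right)G=\binom{m-2}{j-1}G.$$
Let $\xi=1/\Delta_m$ and $A=\sum_{S\ne\emptyset}(|S|-1+\xi)\hat f(S)^2$. By Cauchy–Schwarz and the definition of $\Delta_m$,
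$$G^2\le AG\sum_{i=0}^{m-2}\frac1{i+\xi}\binom{m-2}i\le2^{m-1}AG.$$
Thus $2^{1-m}G\le A$. So (16) is at least
$$(1-\xi)\sum_{S\ne\emptyset}\hat f(S)^2\ \ge\ (1-\xi)2^{-m}\sum_\Omega(f-\hat f(\emptyset))^2\ \ge\ (1-\xi)2^{-m}\sum_\Omega f^2 .$$
This proves the lemma. ∎

Return to the linear hypergraph. For an edge $e$, put $L_e=\sum_{v\in e}\Pi_v$, and fix a feasible configuration outside $e$. Every other edge meets $e$ in at most one vertex. It therefore either forces that vertex to be unoccupied or imposes no condition on $e$. There are two cases.

* If some vertex of $e$ is forced, the remaining vertices of $e$ are independent fair bits. Then $L_e$ has integer eigenvalues on this fibre.
* If no vertex of $e$ is forced, Lemma 4 applies with $m=|e|\ge k$.

So every nonzero eigenvalue of $L_e$ is at least $1-1/\Delta_k$. Summing over ordered pairs,
$$\sum_{u,v\in e,\ u\ne v}\Pi_u\Pi_v=L_e^2-L_e\succeq-L_e/\Delta_k.$$

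If $u$ and $v$ lie in no common edge, they are conditionally independent given the other vertices. Then $\Pi_u$ and $\Pi_v$ commute, so $\Pi_u\Pi_v\succeq0$. By linearity, every other pair lies in exactly one edge. Therefore
$$L^2=L+\sum_{u\ne v}\Pi_u\Pi_v\ \succeq\ L-\frac1{\Delta_k}\sum_eL_e\ \succeq\ \Big(1-\frac\Delta{\Delta_k}\Big)L.$$

The chain is irreducible, so the kernel of $L$ consists of the constants. This proves the bound on the spectral gap. The mixing bound follows because the transition operator is positive semidefinite and $\min\mu\ge2^{-n}$.

Deleting a vertex together with its edges preserves the hypotheses. It multiplies the number of independent sets by the probability that the vertex is unoccupied, which is at least $1/2$. Estimating these $n$ probabilities by sampling gives the FPRAS. ∎

## 6. Tightness for 3-uniform colourings

For $k=3$, condition (B) reads $q\ge7\sqrt\Delta$. The following reduction shows that this is optimal within a factor 14.

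**Proposition 5.** *For $q\ge3$ and $\Delta\ge4q^2$, it is NP-hard to decide whether a 3-uniform hypergraph of maximum degree at most $\Delta$ has a proper $q$-colouring.*

*Proof.* For $q\ge3$, graph $q$-colourability is NP-hard on graphs of maximum degree at most $q+\lceil\sqrt q\rceil-1\le2q$ [13]. Replace each edge $uv$ of such a graph by a new set $X$ of $2q$ vertices, all triples inside $X$, and the triples $\{u,v,w\}$ for $w\in X$.

The proper colourings of $X$ are exactly those using every colour twice. So a colouring of $u$ and $v$ extends to $X$ exactly when their colours differ. All degrees are at most $\max\{4q^2,\binom{2q-1}2+1\}=4q^2$. ∎

The Glauber dynamics cannot reach this range. Take two vertices of each colour, and as edges take all triples consisting of one colour class and one other vertex. The degree is $3(q-1)$, the colouring is proper, and no vertex can be recoloured. So single-site dynamics needs $q=\Omega(\Delta)$ even to be irreducible.
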